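\documentclass[reqno]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}{Remark}[section]
\def\R{\mathbb R}\def\C{\mathbb C}\def\Z{\mathbb Z}\def\SS{\mathbb S}
\def\A{\mathcal A}\def\F{\mathcal F}\def\J{\mathcal J}\def\N{\mathcal N}
\def\tt{\mathbf t}\def\e{\varepsilon}\def\Ot{\widetilde O}
\def\Re{\operatorname{Re}}\def\Im{\operatorname{Im}}\def\tr{\operatorname{tr}}

\begin{document}

\title[Knotted travelling waves of the GP equation]{From braided filaments to arbitrarily knotted travelling waves of the Gross--Pitaevskii equation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $L$ be any knot or link in $\R^3$. We prove that, at every sufficiently small speed, the Gross--Pitaevskii equation
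$$i\partial_t\Psi+\Delta\Psi+(1-|\Psi|^2)\Psi=0\quad\text{in }\R^3$$
has a finite energy travelling wave whose vortex set contains a copy of $L$ as a union of components. Thus quantized vortices of every knot type can move forever without changing shape. The proof has two parts. We first find periodic orbits of a logarithmic $N$-body problem whose closed braids contain $L$. We then turn these orbits into solutions by a reduction that requires no symmetry and allows the orbits to be degenerate.
\end{abstract}
\maketitle

\section{Introduction and statement of the main result}

We consider the Gross--Pitaevskii (GP) equation
\begin{equation}
i\partial_t\Psi+\Delta\Psi+(1-|\Psi|^2)\Psi=0\quad\text{in }\R^3,
\end{equation}
the Hamiltonian flow of the energy
$$E(u)=\int_{\R^3}e(u),\qquad e(u)=\tfrac12|\nabla u|^2+\tfrac14(1-|u|^2)^2 .$$
The profile of a travelling wave $\Psi=u(x-cte_3)$ satisfies
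\begin{equation}\label{TW}
S(u):=-\Delta u+ic\,\partial_3u-(1-|u|^2)u=0 .
\end{equation}
The zero set of $u$ is its vortex set. The description of the finite energy solutions of \eqref{TW}, in two and three dimensions, is the program begun by Jones and Roberts \cite{JR}.

The range of speeds is now largely understood. There are no nonconstant finite energy waves for $c>\sqrt2$ \cite{Gr}. Variational methods \cite{BS,BOS,BGS} led to existence for every $c\in(0,\sqrt2)$. This is due to Mari\c s \cite{Mar} in dimension at least three, and to Gui, Lai, Qin and Wei \cite{GLQW} in the plane, following \cite{BR}.

Much less is known about the shapes that waves can have. Here most results come from Lyapunov--Schmidt reduction, which lifts a solution of a limit problem to GP. In the plane, Liu, Wang, Wei and Yang \cite{LWWY} lifted the KP-I lump as $c\to\sqrt2$, and point vortex configurations were lifted as $c\to0$ in \cite{LW,CP}. In space, this method gives coaxial rings \cite{AHLW} and interacting helices \cite{DPMR1,DPMR2}; see also \cite{Ch}. These three-dimensional solutions have a continuous symmetry, and the helices have infinite energy.

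In three dimensions the first question about shape is topological: which knots and links can travel steadily? For ideal fluids the question goes back to Kelvin \cite{Ke}. Enciso and Peralta-Salas \cite{EP1} realized every link as a set of vortex lines of a steady Euler flow, of infinite energy. They also produced arbitrary vortex knots, for a finite time, in solutions of the GP equation \cite{EP2}. Time-dependent GP filaments governed by the binormal flow are constructed in \cite{PJMW}. In simulations, GP knots typically reconnect and untie \cite{POB,KKI}. The results of \cite{EP1,EP2} rest on approximation theorems for linear equations, which supply arbitrarily many free parameters. No such parameters are available for finite energy solutions of \eqref{TW}. Our main result is that every link occurs nevertheless.

\begin{theorem}\label{main}
Let $L\subset\R^3$ be a smooth oriented link with finitely many components. There is $c_L>0$ such that, for every $c\in(0,c_L)$, equation \eqref{TW} has a smooth finite energy solution $u_c$, tending to $1$ at infinity, with the following properties.
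\begin{enumerate}
\item Zero is a regular value of $u_c$. Hence $u_c^{-1}(0)$ is a smooth link, oriented by the circulation.
\item A union of components of $u_c^{-1}(0)$ is ambient isotopic to $L$.
\item Every other component is a trivial knot or a torus knot.
\end{enumerate}
\end{theorem}

\begin{remark}
Write $c=R^{-1}\log R$. The vortex set is a closed braid, with a number of strands independent of $c$. It lies within distance $O(R/\sqrt{\log R})$ of a circle of radius $R$. Our construction needs the components in (3), and we do not know whether every link is the entire vortex set of a wave. We make no claim of dynamical stability.
\end{remark}

We now describe the proof. The limit problem is a logarithmic $N$-body problem in which the angle along the ring plays the role of time. It is the stationary Klein--Majda--Damodaran system \cite{KMD}, with an extra term caused by the curvature of the ring. For nearly straight filaments, the relation of that system to the Ginzburg--Landau energy was studied in \cite{PK,CJ}.

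The first task is to find a periodic orbit containing $L$. In the field of one heavy body, a light body can oscillate back and forth along an arc. Many strands on this orbit form a flat link diagram, whose crossings can be resolved into $L$. We obtain the required resolution from additional light bodies. The impulse given by a body passing close to a strand changes sign according to the side on which it passes, and these jumps generate all the forces that we need. One more family of bodies holds their phases in place. Finally, each body is replaced by a tight cable of bodies of equal mass.

The second task is to lift the orbit. The twisting phases of the cables are almost neutral, so we cannot assume nondegeneracy, and the reduction must remain variational. Moreover, the linearized GP operator has an unbounded number of small eigenvalues, which come from bending the filaments. We represent bending by a deformation of space. In these coordinates the action is convex up to a fixed finite number of directions, and the estimates lose only powers of $\log R$.

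Section 2 derives the filament system. Section 3 constructs its periodic orbits. Section 4 treats the linearized GP operator, and Section 5 solves the nonlinear problem and proves Theorem \ref{main}.

\medskip
\begin{center}{\bf Notation}\end{center}

We put $\langle z,w\rangle=\Re(z\bar w)$, $c=R^{-1}\log R$ and $\delta=(\log R)^{-1/2}$, where $R\to\infty$. The symbol $\Ot(g)$ means $O(g\log^mR)$ for some fixed $m$. We fix a smooth cut-off $\chi$, equal to $1$ on $[0,1]$ and to $0$ on $[2,\infty)$.

\section{The filament system as a solvability condition for GP}

\subsection{The filament action}
Let $\SS$ be a finite disjoint union of circles $\R/2\pi l_i\Z$, $l_i\in\mathbb N$. It is an $N$-sheeted covering of $\R/2\pi\Z$. A \emph{configuration} is a map $q\in H^1(\SS;\C)$. Its restrictions to the circles are its \emph{loops}, and its values $q_1(t),\dots,q_N(t)$ above $t$ are its \emph{strands}. All strands of one loop have the same mass $m_j>0$. For configurations without collisions, set
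\begin{equation}\label{action}
\A(q)=\int_0^{2\pi}\Big[\sum_j\frac{m_j}2\big(|\dot q_j|^2-(\Re q_j)^2\big)-\sum_{i<j}m_im_j\log|q_i-q_j|\Big]dt .
\end{equation}
This is the sum of a functional of the relative positions and a quadratic form in the barycenter. The kernel of that form is $\mathcal T=\operatorname{span}_\R\{i,\cos t,\sin t\}$. With $\mathbf e(t)=(\cos t,\sin t,0)$, we associate to $q$ the closed braid
$$\gamma_q(t)=R\big[(1+\delta\Re q(t))\,\mathbf e(t)+\delta\Im q(t)\,e_3\big],\qquad t\in\SS .$$

The next notion replaces that of a nondegenerate critical point.

\begin{definition}
Let $\mathcal G$ be a smooth functional on an open subset of a Hilbert space $H$. Let $B$ be a compact smooth domain in a torus. A \emph{persistent family} consists of points $q_b\in H$ and bounded linear maps $\pi_b:H\to\R^{\dim B}$, smooth in $b\in B$, such that:
\begin{enumerate}
\item $\pi_b\circ\partial_bq_b$ is invertible;
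\item $q_b$ is a nondegenerate critical point of $\mathcal G$ on $q_b+\ker\pi_b$;
\item $\min_B\mathcal G(q_b)<\min_{\partial B}\mathcal G(q_b)$.
\end{enumerate}
For $\mathcal G=\A$, we take for $H$ the configurations with zero barycenter.
\end{definition}

Theorem \ref{main} will follow from two propositions.

\begin{proposition}\label{orbits}
For every $L$ there is a persistent family for $\A$, with all masses equal to $2$, such that each $\gamma_{q_b}$ consists of a link isotopic to $L$ and of trivial or torus knots.
\end{proposition}

\begin{proposition}\label{glue}
Let $(q_b)$ be a persistent family for $\A$ with all masses equal to $2$. For all large $R$, equation \eqref{TW} has a smooth finite energy solution, tending to $1$ at infinity, for which zero is a regular value. Its oriented zero set is isotopic to $\gamma_{q_b}$ for some $b$.
\end{proposition}

\subsection{The approximate solution}
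Consider configurations with $|q_i-q_j|\ge d>0$ that lie in a bounded subset of $H^5$. \emph{In this section and in Section 4, constants denoted by $C$ depend only on $\SS$ and $d$.} The symbols $O$, $o$, $\Ot$ and the lower bound on $R$ may also depend on the $H^5$ bound.

Let $\Gamma$ be the image of $\gamma=\gamma_q$, with arclength $s$, unit tangent $\tt$ and curvature vector $\kappa$. A prime denotes $d/ds$ for functions on $\Gamma$. Put $\ell=d\delta R/10$ and $r=\operatorname{dist}(\cdot,\Gamma)$. In $\{r<4\ell\}$ we use normal coordinates $x=\gamma(s)+y$, with $y\perp\tt$. We write $\hat y=y/r$ and $v_0=\tt\times y/r^2$.

Let $V=f(r)e^{i\theta}$ be the planar vortex of degree one. Recall \cite{HH} that $f(r)/r$ has a positive limit at zero, that $f'>0$, and that $f=1-\frac1{2r^2}+O(r^{-4})$ and $f'=O(r^{-3})$ at infinity. The Biot--Savart field
$$v(x)=\frac12\oint_\Gamma\frac{d\gamma\times(x-\gamma)}{|x-\gamma|^3}$$
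is divergence free. It equals $\nabla\Theta$, where $e^{i\Theta}$ is single valued off $\Gamma$ and tends to $1$ at infinity. Our approximate solution is
$$U=U_q=\rho e^{i\Theta},\qquad \rho=1+\chi(r/\ell)(f(r)-1).$$
For a constant $\e>0$, we also use Rosenhead's regularization \cite{Ro}:
\begin{gather*}
W(s)=\frac12\oint_\Gamma\frac{d\tilde\gamma\times(\gamma(s)-\tilde\gamma)}{(|\gamma(s)-\tilde\gamma|^2+\e^2)^{3/2}},\\
\F(\Gamma)=\frac\pi2\oint\!\!\oint\frac{d\gamma\cdot d\tilde\gamma}{(|\gamma-\tilde\gamma|^2+\e^2)^{1/2}}-\pi c\oint_\Gamma x_1\,dx_2 .
\end{gather*}
The variation of $\F$ under a displacement $a$ of $\Gamma$ is
\begin{equation}\label{dF}
\F'(\Gamma)[a]=2\pi\int_\Gamma a\cdot\big(\tt\times(W-\tfrac c2e_3)\big)\,ds .
\end{equation}

\begin{lemma}\label{vel}
In $\{r<2\ell\}$,
\begin{equation}\label{vexp}
v=(1+\tfrac12\kappa\cdot y)\,v_0+W-\tfrac12\log(r/\e)\,\tt\times\kappa+\Ot(R^{-2})(1+r).
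\end{equation}
On each normal disc of radius $2\ell$ we have $\|v-v_0\|_{L^2}\le C$ and $\|v\cdot\tt\|_{L^2}=o(1)$. For $r\ge\ell$ we have $|v|\le C/\ell$ and $|v|\le\Ot(R^{-1})(1+|x|/R)^{-3}$.
\end{lemma}

\begin{proof}
Let $x=\gamma(0)+y$. On the arc $|s|\le R$,
\begin{align*}
\gamma'(s)\times y&=\tt\times y+s\,\kappa\times y+O(rs^2R^{-2}),\\
\gamma'(s)\times(\gamma(0)-\gamma(s))&=\tfrac12s^2\,\tt\times\kappa+O(|s|^3R^{-2}),\\
|x-\gamma(s)|^2&=|\gamma(0)-\gamma(s)|^2+r^2-s^2\kappa\cdot y+O(r|s|^3R^{-2}),
\end{align*}
and $|\gamma(0)-\gamma(s)|^2=s^2+O(s^4R^{-2})$. Up to the stated error, the first numerator contributes $(1+\frac12\kappa\cdot y)v_0$. The second contributes the corresponding part of $W$, with $r$ in place of $\e$. Changing $r$ back to $\e$ produces the logarithm in \eqref{vexp}. The rest of $\Gamma$ is at distance at least $\ell$ from $x$, and its contributions to $v(x)$ and $W(0)$ differ by $\Ot(R^{-2})(1+r)$.

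The same expansions show that the arc contributes $v_0+O(R^{-1}\log(R/r))$. This error is $o(1)$ in $L^2$ of the disc. The rest of $\Gamma$ contributes at most $C/\ell$. At distance $\sigma$ from $x$, its tangent makes an angle $O(\delta+\sigma/R)$ with $\tt$. Its contribution to $v\cdot\tt$ is therefore $O(R^{-1}\log\delta^{-1})=o(1/\ell)$. The bounds for $r\ge\ell$ follow from the integral and from $\oint d\gamma=0$.
\end{proof}

\begin{lemma}\label{err}
Write $S(U)=e^{i\Theta}(S_1+iS_2)$. Then $S_2=0$ for $r\ge2\ell$, and
$$|S(U)|\le\Ot(R^{-1})(1+\log_+r^{-1}),\qquad\|S_1\|_{L^2}+\|(1+r)S_2\|_{L^2}=\Ot(R^{-1/2}).$$
There is a universal value of $\e$ such that, for every field $X=\chi(r/\ell)a(s)$,
\begin{equation}\label{force}
-\int\langle S(U),X\cdot\nabla U\rangle=\F'(\Gamma)[a]+\Ot(R^{-2})\int_\Gamma|a|\,ds .
\end{equation}
\end{lemma}

\begin{proof}
We have $S_1=-\Delta\rho+\rho(|v|^2-cv_3+\rho^2-1)$ and $S_2=-(2v-ce_3)\cdot\nabla\rho$. Put $\omega=v-v_0-\frac c2e_3$. In $\{r<\ell\}$, the equation for $f$ gives
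$$S_1=\frac{f'\,\kappa\cdot\hat y}{1-\kappa\cdot y}+2f\,v_0\cdot\omega+f\Big(|\omega|^2-\frac{c^2}4\Big),\qquad S_2=-2f'\,\hat y\cdot\omega .$$
The bounds now follow from Lemma \ref{vel}.

Next, $\langle S(U),\nabla U\rangle=S_1\nabla\rho+S_2\rho v$. Since $f'=O(r^{-3})$, its integral over a normal disc, with weight $\chi(r/\ell)(1-\kappa\cdot y)$, is
$$\int_{r<\ell}(S_1f'\hat y+S_2fv_0)\,dy+\Ot(R^{-2}).$$
Insert \eqref{vexp} and use $(v_0\cdot\omega)\hat y-(\hat y\cdot\omega)v_0=r^{-1}\omega\times\tt$. Up to $\Ot(R^{-2})$, the result is
$$2\pi(W-\tfrac c2e_3)\times\tt+\pi\kappa\Big[\int_0^\infty f'^2r\,dr+\frac12-\int_0^\infty2ff'\log\frac r\e\,dr\Big].$$
We choose $\e$ so that the bracket vanishes, and compare with \eqref{dF}.
\end{proof}

\subsection{The limit problem}
Let all masses equal $2$. Write the $L^2(\SS)$ gradient of $\frac12\A$ as $-\ddot q+\mathcal K(q)$. The map $\mathcal K$ involves no derivatives. Put $\A_R(q)=\F(\gamma_q)/(\pi R)$.

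\begin{lemma}\label{limit}
We have $\nabla\A_R(q)=-m_R\ddot q+\mathcal K(q)+\mathcal R_R(q)$. Here $\mathcal R_R\to0$ in $C^1$ as a map from $H^5$ to $H^3$, uniformly on the configurations under consideration. The operator $m_R$ is a Fourier multiplier with symbol
$$m_R(n)=1-\frac{\log|n|}{\log R}+O(\delta^2)\qquad\text{for }0<|n|\le R^{1/2}.$$
\end{lemma}

\begin{proof}
Take values $q$ above $t$ and $\tilde q$ above $t+\tau$, with $|\tau|\le\pi$. Put $\varrho=1+\delta\Re q$, $\tilde\varrho=1+\delta\Re\tilde q$ and $\varsigma=2\sin(\tau/2)$. Then
\begin{align*}
R^{-2}|\gamma-\tilde\gamma|^2&=\varsigma^2\varrho\tilde\varrho+\delta^2|q-\tilde q|^2,\\
R^{-2}\dot\gamma\cdot\dot{\tilde\gamma}&=(\varrho\tilde\varrho+\dot\varrho\dot{\tilde\varrho})\cos\tau+(\varrho\dot{\tilde\varrho}-\tilde\varrho\dot\varrho)\sin\tau+\delta^2\Im\dot q\,\Im\dot{\tilde q}.
\end{align*}
The area term of $\A_R$ is $-\frac12\log R\int_\SS\varrho^2$.

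Suppose first that $\tilde q=q(t+\tau)$ lies on the same strand. Put $w=(\varsigma^2+\e^2R^{-2})^{-1/2}$ and $D_\tau q=(\tilde q-q)/\varsigma$. We have $\int w\,d\tau=2\log R+O(1)$. The integrand is $\frac12w$ times a smooth function of $\delta(q,\tilde q,\dot q,\dot{\tilde q},D_\tau q)$, with parameters $\tau$ and $\varsigma^2w^2\in[0,1]$. These five linear maps and their adjoints lose at most one derivative, uniformly in $\tau$. Hence the cubic Taylor remainder contributes $O(\delta^3\log R)=O(\delta)$ to the gradient, in $C^1(H^5,H^3)$.

Since $\int w\,(|\tau|+1-\varsigma^2w^2)\,d\tau=O(1)$, we may set the two parameters equal to $0$ and $1$ in the linear and quadratic terms, at a cost $O(\delta)$. These terms become
$$\frac w2\Big[\frac\delta2\Re(q+\tilde q)-\frac{\delta^2}8\big(\Re(q-\tilde q)\big)^2+\delta^2\Big(\langle\dot q,\dot{\tilde q}\rangle-\frac12|D_\tau q|^2\Big)\Big].$$
The first cancels the linear part of the area term, up to $O(\delta)$. The second contributes $O(\delta^2)$. The third gives $\frac12\int\langle m_R\dot q,\dot q\rangle$, where
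$$m_R(n)=\delta^2\int_{-\pi}^\pi w\Big[\cos n\tau-\frac{\sin^2(n\tau/2)}{2n^2\sin^2(\tau/2)}\Big]d\tau=\delta^2\big(\log(R/|n|)+O(1)\big).$$
The quadratic part of the area term is $-\frac12\int(\Re q)^2$.

Now consider two different strands. For a small fixed $\tau_0$, the region $|\tau|\ge\tau_0$ contributes $O(\delta)$ to the gradient. For $|\tau|\le\tau_0$, the number $z=|q-\tilde q|$ is bounded below. The integrand is then $\frac12\cos\tau\,(\varsigma^2+\delta^2z^2)^{-1/2}$, plus a function of $(q,\tilde q,\dot q,\dot{\tilde q})$ whose derivatives are $O(\delta/(|\tau|+\delta))$. The $z$-derivatives of the main term are $O(\delta^2/(|\tau|+\delta)^3)$. We may therefore evaluate both strands at the same time, at a cost $O(\delta)$. Integration in $\tau$ gives a constant, plus $-\log z+o(1)$, with convergence of all derivatives. Summing over ordered pairs gives the interaction in $\frac12\A$.
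\end{proof}

\section{The periodic orbits of the filament system}

This section proves Proposition \ref{orbits}. The parameter $R$ plays no role in it.

\subsection{One light body}
In the field of a unit mass at the origin, a massless body satisfies
\begin{equation}\label{one}
\ddot z=-\Re z-1/\bar z .
\end{equation}
Let $\A_0$ be the corresponding action. The linearized operator is $\mathcal Ly=\ddot y+\Re y-\bar y/\bar z^2$. Solutions of $\mathcal Ly=0$ are called Jacobi fields. The two families below are analogues of the banana and loop orbits of galactic dynamics \cite{MS}.

\begin{lemma}\label{two}
For large $A$, equation \eqref{one} has periodic solutions $x_A$ and $p_A$, analytic in $A$, with $z(0)=A$ and $z(-t)=\overline{z(t)}$. They have the following properties as $A\to\infty$.
\begin{enumerate}
\item Their periods are $T=4\pi(1-A^{-2}+o(A^{-2}))$ and $T_p=2\pi(1-A^{-2}+o(A^{-2}))$.
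\item We have $x_A(T/2-t)=x_A(t)$, and $x_A$ runs back and forth along a regular embedded arc $\mathcal C$. We have $p_A(t+T_p/2)=-p_A(t)$, and $p_A$ runs along a simple closed curve, which we call an oval.
\item Write $z=A\xi+i\zeta/A$. On $[0,\pi]$ we have $\xi\to\cos t$, while $\zeta\to\pi\min(t,\frac\pi2)$ for $x_A$ and $\zeta\to\frac\pi2\min(t,\pi-t)$ for $p_A$. Jacobi fields with fixed data at $t=0$, or at $t=T/4$ for $x_A$, converge to solutions of $\ddot y=-\Re y$. All these limits are uniform, and hold in $C^1$ away from the zeros of $\cos t$.
\item For each family the Floquet multipliers are $1,1,e^{\pm2\pi i\varrho(A)}$, and $A\varrho(A)$ has a positive limit.
\end{enumerate}
\end{lemma}

\begin{proof}
With $\epsilon=A^{-2}$ and $D=\xi^2+\epsilon^2\zeta^2$, equation \eqref{one} reads
$$\ddot\xi=-\xi-\epsilon\xi/D,\qquad\ddot\zeta=-\epsilon\zeta/D .$$
Take the data $(\xi,\dot\xi,\zeta,\dot\zeta)=(1,0,0,\eta)$, with $\eta\in[1,4]$. Suppose that $\zeta$ and $\dot\zeta$ stay bounded, and that $\zeta$ is bounded below where $\xi$ is small. Conservation of energy then gives $\dot\xi^2+\xi^2=1+o(1)$. Using $\xi$ as the variable near its zero, we find $\int\epsilon|\xi|/D\,dt\to0$, while $\epsilon\zeta/D$ tends to $\pi$ times the Dirac mass at $\pi/2$. By continuity these assumptions hold on $[0,\pi+1]$, and there
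$$\xi\to\cos t,\qquad\zeta\to\eta t-\pi(t-\pi/2)_+ .$$

To treat the linearization, put $w=\chi(4|\xi|)/(\bar z\dot{\bar z})$, $\beta=\bar z^{-2}+\dot w$ and $\upsilon=\dot y+w\bar y$. The equation $\mathcal Ly=0$ becomes
\begin{equation}\label{gauge}
\dot y=\upsilon-w\bar y,\qquad\dot\upsilon=-\Re y+\beta\bar y+w\bar\upsilon-|w|^2y .
\end{equation}
Near $\xi=0$, equation \eqref{one} gives $\beta=\dot{\bar z}^{-2}(\Re z/\bar z+|z|^{-2})$. Thus $\|w\|_{L^1}=O(\epsilon|\log\epsilon|)$ and $\|\beta\|_{L^1}+\|w\|_{L^2}^2=O(\epsilon)$. This proves the convergence of the Jacobi fields. In particular, the limits above hold in $C^1$ with respect to $\eta$.

At the zero of $\dot\xi$ near $\pi$, impose $\dot\zeta=0$ to obtain $x_A$, or $\zeta=0$ to obtain $p_A$. The limit equations have the simple roots $\eta=\pi$ and $\eta=\pi/2$. The implicit function theorem and reflection give two locally unique analytic families. By the intermediate value theorem, some $\eta=\pi/2+o(1)$ gives $\dot\zeta=0$ when $\xi=0$. That orbit is symmetric about both axes, and by uniqueness it is $p_A$. Embeddedness follows from the monotonicity of $\xi$ and the sign of $\zeta$. The arc is regular at its ends because $\ddot x_A\ne0$ there. The polar angle of $(\xi,-\dot\xi)$ has derivative $1+\epsilon\xi^2/(D(\xi^2+\dot\xi^2))$, which gives (1).

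It remains to prove (4). Regard \eqref{gauge} as a perturbation of the system with $w=\beta=0$. Over a period $T_*$, the unperturbed monodromy is $I+O(\epsilon)$ on the real parts. On the imaginary parts it is $\left(\begin{smallmatrix}1&T_*\\0&1\end{smallmatrix}\right)$. By Duhamel's formula, the trace of the true monodromy is
$$4-T_*\int_0^{T_*}(\Re\beta+|w|^2)\,dt+O(\epsilon^2\log^2\epsilon).$$
Divide the integral by $\epsilon$. At each zero of $\xi$, the terms $\dot{\bar z}^{-2}|z|^{-2}$ and $|w|^2$ each contribute $\pi/|\zeta|+o(1)$. The rest converges boundedly to the derivative of the smooth periodic function $\tan t-\chi(4|\cos t|)/(\sin t\cos t)$, so it contributes $o(1)$. The trace is therefore $4-C_*\epsilon+o(\epsilon)$ with $C_*>0$.
\end{proof}

Suppose one of these orbits has period $2\pi l/n$, where $l$ is even and $n$ is a prime not dividing $l$. It defines a loop on $\R/2\pi l\Z$. We call the orbit \emph{admissible} if the kernel of $\mathcal L$ on this loop is spanned by $\dot z$. This holds if $n\varrho\notin\Z$ and the period has nonzero derivative in $A$. Indeed, the second condition makes the Jordan block of the multiplier $1$ nontrivial. By (1), (4) and analyticity, $\varrho$ is not an affine function of the period on any interval. The next lemma therefore shows that admissible orbits are dense in both families.

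\begin{lemma}\label{arith}
Let $\varphi_1,\dots,\varphi_m$ be real analytic and not affine on an open interval. For all $\omega$ in the interval outside a countable set, and all large primes $n$, there is an even $l=n\omega+O(1)$ such that $n\varphi_j(l/n)\notin\Z$ for all $j$.
\end{lemma}

\begin{proof}
Take $\omega$ such that all $\varphi_j'(\omega)$ are irrational. Consider $m+1$ consecutive even integers next to $n\omega$. If all of them fail, then two of them, $l$ and $\tilde l$, fail for the same $j$. Then $(\tilde l-l)\varphi_j'(\omega)+o(1)$ is an integer, which is impossible for large $n$.
\end{proof}

We need to know how the curves meet. In the coordinates $(\xi,\zeta)$ attached to $A$, the upper half of $\mathcal C$ tends to the graph of $\pi\arccos\xi_+$. The upper half of the oval $p_{aA}$ tends to the graph of $\frac\pi{2a}\arccos(|\xi|/a)$. Comparing values and slopes gives the following facts for large $A$.

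\begin{itemize}
\item[(G1)] For $a$ near $3/4$, the oval $p_{aA}$ is disjoint from $\mathcal C$. It meets each oval with $a\in[2,3]$ transversally at four points.
\item[(G2)] For $a\in[2,3]$, the oval $p_{aA}$ meets $\mathcal C$ transversally at exactly two points. These are $x_A(t_1)=p_{aA}(t_2)$, where $0<t_1,t_2<\pi/2$, and its conjugate.
\item[(G3)] None of $t_1$, $t_2$, $t_1\pm t_2$ is an affine function of the period of $p_{aA}$ on a subinterval of $[2,3]$.
\end{itemize}

For (G3), note that the limits of $t_1,t_2$ satisfy $t_2=2at_1$ and $\cos t_1=a\cos t_2$. They are analytic for $a>1$, with $t_1=\frac\pi{4a}+O(a^{-2})$ and $t_2=\frac\pi2-\frac1a+O(a^{-2})$ as $a\to\infty$. An affine relation on a subinterval extends to $[2,3]$. If one held for arbitrarily large $A$, the limit would be affine in $a^{-2}$, contrary to these expansions.

Fix an interval $[t_-,t_+]$ in the interior of the limiting range of $t_1$ on $[2,3]$, and put $J=x_A([t_-,t_+])$. Every point of $J$, and of its conjugate $\bar J$, lies on an oval with $a\in[2,3]$.

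\subsection{Resolving a flat diagram}
Let $x=x_A$ be admissible, with period $T=2\pi l_*/k$. For each component of $L$ take a loop $x_i=x(\cdot+\tau_i)$, where $\tau_i-\tau_j\notin\pi\mathbb Q$ for $i\ne j$. All their strands lie on $\mathcal C$. They meet at finitely many \emph{crossings}. At each crossing exactly two strands meet, with opposite nonzero velocities.

Let $y=(y_i)$ be a vector field along these loops. Its \emph{separation} at a crossing is the component normal to $\mathcal C$ of the difference of its two values there. If no separation vanishes, then $x_i+\mu y_i+O(\mu^2)$ is a closed braid for small $\mu>0$. Its isotopy class depends only on the signs of the separations, and is unchanged by small changes of the $\tau_i$.

The next lemma uses the classical idea of descending diagrams. Compare the representation of links by crossing changes in torus braids in \cite{Man}.

\begin{lemma}\label{heights}
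One can choose $x$, with $A$ arbitrarily large, and a smooth field $y^*$ with nonzero separations, such that the resulting braid has link type $L$, and $\mathcal Ly_i^*(t)=0$ whenever $x_i(t)\notin J\cup\bar J$.
\end{lemma}

\begin{proof}
We first construct a field $Y$ transverse to $\mathcal C$ such that $Y(x(t))$ is a Jacobi field outside $J\cup\bar J$. On the end piece $[t_+,T/4]$, take the Jacobi field with data $(y,\dot y)=(i,0)$ at $T/4$. It is even about $T/4$, so it is a function of position. It is transverse, because it tends to $i$ while the arc is almost horizontal there. The other end is symmetric. On $[-t_+,t_+]$, take the data $(1,i)$ at $t=0$. This field tends to $\cos t+it$ in $C^1$, so
$$A^{-1}\Im(\bar y\dot x)=\epsilon\dot\zeta\Re y-\dot\xi\Im y>0 .$$
Adjust the signs of the three fields and join them by a partition of unity on $J\cup\bar J$.

We shall take $y_i^*=h_i(t)Y(x_i(t))$, where the height $h_i$ is locally constant outside $J\cup\bar J$. The link is then drawn in the solid torus $\mathcal C\times\R\times(\R/2\pi\Z)$. Parametrize $J$ by $[t_-,t_+]$. In the annulus $J\times(\R/2\pi\Z)$, each loop $x_i$ projects to segments of slopes $\pm1$. Successive segments of the same slope differ by a rotation through the angle $T$.

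By Alexander's theorem \cite{Al}, $L$ is represented by a closed braid $\mathfrak b$ over this annulus. After compressing it, we may assume that its projection lies in the interior and has slopes in $(-1,1)$. We approximate the projection uniformly by closed zigzags of slopes $\pm1$, keeping the heights. This does not change the braid type. Neither does a displacement of the edges by less than some $\eta_0>0$.

By Lemma \ref{arith}, we can let $k\to\infty$ while $T/2\pi$ tends to an irrational number. There is then a fixed $k_0$ such that any $k_0$ consecutive segments of one slope are $\eta_0$-dense. Choose the $j$-th edge of the $i$-th zigzag inside the $j$-th block of $k_0$ periods of $x_i$. In this way $\mathfrak b$ is drawn on the projection of the loops, with its edges in the correct cyclic order. Between two consecutive edges, $x_i$ makes a closed detour based at their common vertex.

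On the edges, let $h_i$ be the height of $\mathfrak b$, changed slightly so that the two heights at each vertex differ. Assign to the detours disjoint slabs of heights, all above $\mathfrak b$. On a detour, $h_i$ climbs into its slab just after the vertex, decreases within the slab, and comes down just before returning to the vertex. The climb and the final descent are so short that they contain no crossing. The decrease is strict over the interior of $J\cup\bar J$, and $h_i$ is constant on each time interval spent outside that set. Such an interval is shorter than $2\pi$, so it does not cross itself. Thus the heights differ at every crossing.

The highest detour is a descending arc, alone in its slab, so an isotopy contracts it to its vertex. Removing the detours from the top down leaves $\mathfrak b$.
\end{proof}

\subsection{Producing the force}
We now fix $x$, $\tau_i$ and $y^*$. For a force $F=(F_i)$ along the loops $x_i$, let $\mathcal GF$ be the field $y$ with $y_i\perp\dot x_i$ in $L^2$ and $\mathcal Ly_i-F_i\in\R\dot x_i$. Let $\Lambda(F)$ be the finite vector consisting of the numbers $\int\langle F_i,\dot x_i\rangle$ and the separations of $\mathcal GF$. The map $\Lambda$ is given by integration against a Lipschitz kernel. We note that
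\begin{equation}\label{static}
\Lambda(F)=0\quad\text{if }F_i(t)=F_0(x_i(t))\text{ for a bounded function }F_0\text{ on }\mathcal C .
\end{equation}
Indeed, the integrals vanish by time reversal. By uniqueness, $\mathcal GF$ has the symmetries of $x$, so it too is a function of position.

For two loops $z$ and $p$, define
$$M_{z,p}(\theta)=-\int_0^{2\pi}\sum_{i,j}\log|z_i(t)-p_j(t+\theta)|\,dt,$$
where the sum runs over their strands. Suppose that their traces meet transversally, with nonzero velocities. Near a collision,
\begin{equation}\label{factor}
z_i(t)-p_j(t+\theta)=(t-t_*(\theta))\,g(t,\theta),
\end{equation}
with $g$ and $t_*$ analytic. At the collision, $g=\dot z-\dot p$ and $t_*'=\dot p/(\dot z-\dot p)\notin\R$. Hence, locally,
\begin{equation}\label{kink}
M_{z,p}(\theta)=-\pi\sum|\Im t_*(\theta)|+\text{a smooth function},
\end{equation}
with one term for each collision. So $M_{z,p}$ is piecewise smooth, and its derivative jumps down at each collision phase.

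Consider ovals $p^j(\cdot+\theta_j)$ with weights $m_j>0$. The force that they exert on a strand $z$, and their potential for the phase of $x$, are
$$F=-\sum_jm_j\sum_{\text{strands }p\text{ of }p^j}\frac{z-p(t+\theta_j)}{|z-p(t+\theta_j)|^2},\qquad\mathcal M(\tau)=\sum_jm_jM_{x,p^j}(\theta_j-\tau).$$
We say that the ovals \emph{resolve $L$} if $\mathcal M$ has nondegenerate critical points $\tilde\tau_i$ near $\tau_i$ with two properties. First, the loops $x(\cdot+\tilde\tau_i)$ do not collide with the ovals. Second, along these loops the separations of $\mathcal GF$ have the same signs as those of $y^*$. This is an open condition.

\begin{lemma}\label{resolve}
There are finitely many admissible ovals with $a\in[2,3]$, each traversed in one of the two directions, with phases $\theta_j^*$ and rational weights, that resolve $L$ and do not collide with each other.
\end{lemma}

\begin{proof}
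Let $p$ be an admissible oval of period $2\pi l/n$, with $n\ne k$. A collision of $p(\cdot+\theta)$ with the loops $x_i$ has a type. The type consists of the index $i$, one of the two points in (G2), and the direction in which $x_i$ passes that point. For each type, the collision phases form the coset
$$\tau_i\pm t_1\pm t_2+\iota T/2+\frac{2\pi}{nk}\Z,\qquad\iota\in\{0,1\}.$$
The four sign patterns correspond to the four types with a given $i$. Since $n$ and $k$ are coprime, each such phase gives exactly one collision of that type, and each of the $k$ passages of $x_i$ occurs at some phase.

Two cosets with the same signs are disjoint, because $\tau_i-\tau_j\notin\pi\mathbb Q$. If two cosets with different signs meet, then $n\varphi(l/n)\in\Z$ for one of finitely many functions $\varphi$. By (G3), none of these functions is affine. By Lemma \ref{arith}, there is therefore a dense set of $a\in[2,3]$ for which the oval is admissible and collisions occur one at a time. Split this set into two dense subsets. Traverse the ovals of the first subset forwards and those of the second backwards.

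Let $F_{p,\theta}$ be the force of one such oval with unit weight. Let $\mathcal V$ be the span of the vectors $\Lambda(F_{p,\theta})$, over all these ovals and all phases without collision. By \eqref{factor} and the Plemelj formula, $\Lambda(F_{p,\theta})$ is bounded and has one-sided limits at a collision phase. The difference of these limits is $\Lambda$ of a nonzero point force at the collision, in the direction $i(\dot x_i-\dot p)$. The space $\mathcal V$ is closed, and the two directions $i(\dot x_i\pm\dot p)$ are independent. Hence $\mathcal V$ contains $\Lambda$ of every point force applied over $J\cup\bar J$. In particular it contains $\Lambda(\mathcal Ly^*)$. Moreover, averages over short intervals of phases also span $\mathcal V$. We obtain finitely many ovals and bounded functions $g_p$ such that
$$\Lambda(\mathcal Ly^*)=\sum_p\int g_p(\theta)\,\Lambda(F_{p,\theta})\,d\theta ,$$
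each integral being over a period.

The average of $F_{p,\theta}$ in $\theta$ depends only on position. By \eqref{static}, we may add a constant to each $g_p$. By \eqref{kink}, the pointwise second derivative of $M_{x,p}$ has positive mean. After adding large constants, we therefore have $g_p>0$ and
$$\sum_p\int g_p(\theta)M_{x,p}''(\theta-\tau_i)\,d\theta>0\quad\text{for every }i.$$
The integral of a vector-valued function against a positive measure is a positive combination of finitely many of its values. Thus there are finitely many phases and positive weights for which $\Lambda(F)=\Lambda(\mathcal Ly^*)$ and $\mathcal M''(\tau_i)>0$. Then $\mathcal M'(\tau_i)=\int\langle\mathcal Ly_i^*,\dot x_i\rangle=0$, and $\mathcal GF$ has the same separations as $y^*$. So these ovals resolve $L$.

Two of our ovals either meet in finitely many points, or coincide and have the same direction. They therefore collide only for a discrete set of relative phases. A small change of the phases and weights completes the proof.
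\end{proof}

The ovals also interact with each other, and this could move their phases. We prevent it with one more oval.

\begin{lemma}\label{pin}
One can add an admissible oval $p^0$, with phase $\theta_0=0$ and integer weight $m_0$, so that the following holds. There is a compact smooth domain $B_0$ of phases $(\theta_j)_{j\ge1}$ on which the ovals resolve $L$ and do not collide, and the function
$$g(\theta)=\sum_{0\le i<j}m_im_jM_{p^i,p^j}(\theta_j-\theta_i)$$
satisfies $\min_{B_0}g<\min_{\partial B_0}g$.
\end{lemma}

\begin{proof}
Take $p^0$ with $a$ near $3/4$ and period $2\pi l_0/n_0$, where $n_0\to\infty$. Put $m_0=n_0$. The strands of $p^0$ are equally spaced in time along the oval, which stays away from $\mathcal C$ by (G1). Near $\mathcal C$, their potential is therefore independent of $t$, up to an error that decays in $C^2$ faster than any power of $n_0$. A potential independent of $t$ adds a constant to $\mathcal M$. By \eqref{static}, it changes no separation, whatever the phases $\tilde\tau_i$. So the ovals still resolve $L$, for $\theta$ in a neighborhood of $\theta^*$ independent of $n_0$.

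The function $M_j=M_{p^0,p^j}$ has period $2\pi/n_0$. By (G1) and \eqref{kink}, its derivative has a downward jump of size at least $c_1>0$, and $M_j''\le C_1n_0$ between jumps. The constants are independent of $n_0$. On one side of the jump, $M_j$ starts to decrease at rate at least $c_1/2$. It follows that $\operatorname{osc}M_j\ge c_2/n_0$.

Let $I_j$ be an interval of length $2\pi/n_0$ that contains $\theta_j^*$ and whose endpoints are maximum points of $M_j$. On $\prod I_j$, each term $m_0m_jM_j$ has oscillation at least $c_2m_j$. The remaining terms of $g$ are smooth there, with oscillation $O(1/n_0)$. Hence every minimum point of $g$ on this box is interior. None lies at a collision phase, since a derivative jumps down there. Take for $B_0$ a small neighborhood of the set of minimum points.
\end{proof}

\subsection{Passing to equal masses}

\begin{lemma}\label{split}
Given a persistent family for $\A$, any loop of mass $m=m_++m_-$ can be replaced by two loops of masses $m_\pm>0$ so as to obtain a new persistent family. Both new loops are as close to the old one as desired in the uniform norm, and the other loops move as little as desired.
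\end{lemma}

\begin{proof}
Let the loop be $z$, defined on $\R/2\pi l\Z$. Write the two new loops as $z\pm m_\mp w/m$. The barycenter is unchanged, and the action becomes
$$\A(q)+\frac{m_+m_-}m\int_0^{2\pi l}\Big(\frac12|\dot w|^2-m\log|w|\Big)dt+\int\mathcal W(q,w)\,dt,$$
where $\mathcal W$ is smooth and $O(|w|^2)$. The equation for $w$ is $\ddot w=-m/\bar w+\mathsf Tw+O(|w|^2)$. Here $\mathsf T$ is a symmetric matrix depending on $q(t)$. The remainder may couple the $l$ strands of $w$, which we treat as a system on $[0,2\pi]$.

For a large integer $n$, set
$$w=\frac{\sqrt m}n\Big(1+\frac\alpha n\Big)e^{i(nt+\phi)},\qquad\Big(1+\frac\alpha n\Big)^2(n+\dot\phi)=n+\lambda,\qquad Ze^{i\sqrt2nt}=\alpha-\lambda-\frac{i\dot\alpha}{\sqrt2\,n}.$$
Write $g_1+ig_2=e^{-i(nt+\phi)}\mathsf Te^{i(nt+\phi)}$ and $\alpha_0=\alpha-\lambda=\Re(Ze^{i\sqrt2nt})$. Up to $O(1/n)$, the equations are
$$\dot\lambda=g_2,\qquad\dot\phi=-\lambda-2\alpha_0,\qquad\dot Z=-e^{-i\sqrt2nt}\Big[g_2+\frac i{\sqrt2}\big(4\lambda\alpha_0+5\alpha_0^2+g_1\big)\Big].$$
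Since $\mathsf T$ is symmetric, $g_2$ has zero mean in the angle $nt$. Integrating the oscillating terms by parts shows that the flow converges, in $C^1$ with respect to the data, to the flow of
$$\dot\lambda=0,\qquad\dot\phi=-\lambda,\qquad\dot Z=-i\sqrt2\lambda Z .$$
The convergence is uniform for $q$ in an $H^1$ neighborhood of the family.

Critical points in $w$ under the constraint $w(0)\in e^{i\vartheta}\R$ are given by the following boundary conditions: $\phi(0)=\phi(2\pi l)=\vartheta$, and $\alpha$ and $\dot\alpha$ are periodic. Let $n\to\infty$ with $e^{2\pi i\sqrt2nl}\to-1$. The limit boundary problem has the nondegenerate solution $\lambda=Z=0$. We obtain a nondegenerate constrained critical point $w(q,\vartheta)$. It is $O(1/n)$ in the uniform norm, together with its first derivatives in $(q,\vartheta)$.

After substitution of $w(q,\vartheta)$, the action is $\A(q)+C_n+o(1)$, with $C_n$ a constant. Its $q$-derivative converges in $C^1$ to $\A'(q)$. The implicit function theorem on $q_b+\ker\pi_b$ now gives a persistent family over $B\times(\R/2\pi\Z)$.
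\end{proof}

\begin{proof}[Proof of Proposition \ref{orbits}]
Take one strand of mass $1$, and give the ovals of Lemma \ref{pin} the masses $\mu m_j$, with $\mu$ small and rational. When the barycenter is zero, the heavy strand is at $-\mu\Sigma$, where $\Sigma$ is the weighted sum of the other strands. The action has the smooth expansion
$$\mu\sum_jm_j\A_0(p^j)+\mu^2\A_1+O(\mu^3).$$
By admissibility, the phases parametrize a nondegenerate critical torus of the first term. On this torus $\Sigma=0$, because each oval is centrally symmetric and has an even number of strands. Hence $\A_1$ equals $g$ plus a constant there.

By the implicit function theorem, for small $\mu$ we obtain a persistent family $(q_b)$ over $B=(\R/2\pi l\Z)\times B_0$. The first factor acts by translation in time, and $l$ is a common multiple of all the numbers of strands, including $l_*$. The heavy strand is at distance $O(\mu^2)$ from the origin.

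Let $\mathcal B(q,z)$ be the action of a massless loop $z$ on $\R/2\pi l_*\Z$ in the field of $q$. On the circle of phases of $x$, the Lyapunov--Schmidt reduction of $\mathcal B(q_b,\cdot)$ is a constant plus $\mu\mathcal M+O(\mu^2)$. Since the ovals resolve $L$, this functional has nondegenerate critical points
$$z_{i,b}=x(\cdot+\hat\tau_i)+\mu(\mathcal GF)_i+O(\mu^2),\qquad\hat\tau_i=\tilde\tau_i+O(\mu),$$
up to the common time translation. They are smooth in $b$. Together they form a closed braid of link type $L$. We fix such a $\mu$.

Now give these loops a small mass $\nu$. In the old barycentric coordinates, the action of the relative motion is $\A(q)+\nu\sum_i\mathcal B(q,z_i)+O(\nu^2)$. Divide the equations for the $z_i$ by $\nu$. At $\nu=0$, the linearized system on $\ker\pi_b\times H^1$ is triangular and invertible. So for small $\nu$ we again have a persistent family over $B$.

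Choose $\nu$ so that all the other masses are integer multiples of it. Apply Lemma \ref{split} finitely many times, until all masses equal $\nu$. The loops $z_i$ are never split. The heavy strand is a trivial knot, and the braid of an oval lies on an unknotted torus. Splitting preserves the knot type of each loop. Finally, a dilation of $q$ changes the common mass to $2$.
\end{proof}

\section{The linearized GP operator}

\subsection{The action and its coordinates}
Let $\mathcal U$ be the set of functions $u=(1+g)e^{i\sigma}$, where $g\in H^1(\R^3)$, $\sigma\in L^6$ is real, and $\nabla\sigma\in H^2$. Convergence in $\mathcal U$ means convergence of suitable representatives $(g,\sigma)$. As in \cite{Mar}, define
$$P(u)=\int\langle ig,\partial_3g\rangle+(|1+g|^2-1)\partial_3\sigma,\qquad I(u)=E(u)-\frac c2P(u).$$
The integrand of $P$ is $\langle iu,\partial_3u\rangle-\partial_3(\Im g+\sigma)$. Hence $P$ does not depend on the representation, because an integrable derivative of an $L^6$ function has integral zero. The gradient of $I$ is $S$.

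Let $\mathsf E_K\subset L^2(\SS;\C)$ be the span of the frequencies $|n|\le K$, and let $P_K$ be the projection onto it. Fix a smooth, radial, nonincreasing mollifier $k$ supported in the unit ball of $\R^3$. Put $\Pi_tx=x\cdot\mathbf e(t)+ix_3$. For $Q\in\mathsf E_R$, set
\begin{equation}\label{J}
Z(t)=\Pi_t\int\nabla k(x-\gamma_Q(t))\,|u(x)|^2dx,\qquad\J(u,Q)=I(u)+\frac R2\int_\SS|P_RZ|^2dt .
\end{equation}
The last term ties $Q$ to the vortices of $u$. It will vanish at the solution.

Let $q\in\mathsf E_{\sqrt R}$ be as in Section 2.2. We introduce coordinates $(\psi,a)$ near $(U_q,q)$. For $p\in\mathsf E_R$, put
$$a=\gamma_{q+p}-\gamma_q,\qquad X=\chi(r/\ell)a(s),\qquad M=DX,\qquad\Phi=\mathrm{id}+X .$$
For $\psi:\R^3\to\C$, write $\psi=e^{i\Theta}(\eta+i\rho\varphi)$, with $\eta$ and $\varphi$ real. We use the norm
$$\|(\psi,a)\|_*^2=\|\psi\|^2_{H^1(r<2)}+\int_{r>1}\big(|\nabla\eta|^2+\eta^2+|\nabla\varphi|^2\big)+\|a'\|^2+R^{-2}\|a\|^2,$$
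and take $\psi$ in the completion of $C_c^\infty$. Unmarked norms are $L^2$ norms, taken with respect to $ds$ on $\Gamma$. Put
$$\sigma_0=(1-\chi(r))\varphi,\qquad\sigma=\Sigma_q\psi:=k*\sigma_0,\qquad h=\psi-i\sigma U,\qquad w=(U+h)e^{i\sigma}.$$
The point with coordinates $(\psi,a)$ is $(u,Q)=(w\circ\Phi^{-1},q+p)$. We write $\J_q(\psi,a)=\J(u,Q)$. Perturbing the phase multiplicatively away from the vortices is a device of \cite{PKM}. The mollification makes the resulting functional smooth.

The Sobolev inequality in $\{r>\ell\}$, followed by integration in $r$, gives
\begin{equation}\label{hardy}
\int_{1<r<2\ell}\frac{\varphi^2}{r^2}\le\Ot(1)\int_{r>1}|\nabla\varphi|^2 .
\end{equation}

\begin{lemma}\label{smooth}
On the ball $\|(\psi,a)\|_*\le R^{-1/4}$, the functional $\J_q$ is smooth, and its second and third derivatives have norm $\Ot(1)$. Moreover,
\begin{equation}\label{first}
\J_q'(0)[\psi,a]=\pi R\,\A_R'(q)[p]+\Ot(R^{-1/2})\|(\psi,a)\|_* .
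\end{equation}
\end{lemma}

\begin{proof}
We have $\|h\|_{H^1}+\|\nabla\sigma\|_{H^2}\le C\|(\psi,0)\|_*$, and $\nabla U$ is bounded. Bernstein's inequality for $p\in\mathsf E_R$ and Lemma \ref{vel} give
$$\|M\|_{L^\infty}+\|M\sqrt{e(U)}\|+c\|M\|\le\Ot(1)\|(0,a)\|_* .$$
In particular, $\Phi$ is a diffeomorphism. Let $j(w)=\langle iw,dw\rangle$ and $\Omega=d\Phi_1\wedge d\Phi_2-dx_1\wedge dx_2$. A change of variables gives
\begin{equation}\label{pull}
\begin{aligned}
I(u)={}&\int\Big[\tfrac12|(1+M)^{-T}\nabla w|^2+\tfrac14(1-|w|^2)^2\Big]\det(1+M)\\
&-\frac c2P(w)-\frac c2\int j(w)\wedge\Omega .
\end{aligned}
\end{equation}
The form $\Omega$ is closed and has compact support, so exact terms in $j(w)$ may be dropped. Also $dX_1\wedge dX_2=\frac12(a\cdot\mathbf e)^2\,d(\chi(r/\ell)^2)\wedge dt$, where $t$ is the parameter of the nearest point of $\Gamma$. Since $|v|\le C/\ell$ on the support of this form,
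\begin{equation}\label{area}
c\,\Big|\int j(U)\wedge dX_1\wedge dX_2\Big|\le\frac{Cc}R\|a\|^2\le C\ell^{-2}\|a\|^2 .
\end{equation}
The integrands in \eqref{pull} are polynomials in $(h,\nabla h,\nabla\sigma)$, with coefficients that are smooth in $M$. The estimates above and the embedding $H^1\subset L^6$ bound their second and third derivatives.

In these coordinates,
$$Z(t)=\Pi_t\int\nabla k\big(x-\gamma_q(t)+X(x)-a(t)\big)\,|U+h|^2\det(1+M)\,dx .$$
This depends only on $h$ and $a'$ within a bounded distance of $\gamma_q(t)$. So $Z$ is a smooth map into $L^2(R\,dt)$, with derivatives $\Ot(1)$. For a straight vortex the integral vanishes by symmetry. Hence $Z=O(1/R)$ at the origin, and its norm there is $O(R^{-1/2})$. Finally, the first variation of $I$ is $\int\langle S(U),\psi-X\cdot\nabla U\rangle$. Formula \eqref{first} follows from Lemma \ref{err} and \eqref{hardy}.
\end{proof}

\subsection{The planar vortex}
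We use the following theorem of del Pino, Felmer and Kowalczyk \cite{PFK}. On the space of functions with $\int_{\R^2}|\nabla\psi|^2+(1-f^2)|\psi|^2+\langle V,\psi\rangle^2<\infty$, the form
$$\int_{\R^2}|\nabla\psi|^2-(1-f^2)|\psi|^2+2\langle V,\psi\rangle^2$$
is nonnegative, and it vanishes only on the span of $\partial_1V$ and $\partial_2V$.

In the plane, write $\psi=e^{i\theta}(\eta+if\varphi)$ and $\sigma_0=(1-\chi(r))\varphi$. For $r_0>2$, let $\mathcal Q_{r_0}(\psi)$ be the second derivative at $\lambda=0$ of the energy of $(V+\lambda(\psi-i\sigma_0V))e^{i\lambda\sigma_0}$ on the disc $B_{r_0}$. For $r>2$, its integrand is
\begin{equation}\label{polar}
|\nabla\eta|^2+(3f^2-1+r^{-2})\eta^2+f^2|\nabla\varphi|^2+4fr^{-2}\eta\,\partial_\theta\varphi .
\end{equation}
Since $V$ is a solution, $\mathcal Q_{r_0}$ is unchanged when a real multiple of $iV$ is added to $\psi$. Let $k_0(y)=\int_\R k(y,s)\,ds$, and put
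\begin{gather*}
[\psi]_{r_0}^2=\min_{\lambda\in\R}\|\psi-i\lambda V\|^2_{H^1(B_2)}+\int_{1<r<r_0}\big(|\nabla\eta|^2+\eta^2+|\nabla\varphi|^2\big),\\
\mathsf m(\psi)=2\int\langle V,\psi\rangle\nabla k_0\,dy .
\end{gather*}
For $\alpha\in\R^2$ we have $\mathsf m(\alpha\cdot\nabla V)=\lambda_0\alpha$, with a constant $\lambda_0<0$.

\begin{lemma}\label{planar}
For each $\vartheta>0$ there are $c_0>0$ and arbitrarily large $r_0$ such that $\mathcal Q_{r_0}(\psi)+\vartheta|\mathsf m(\psi)|^2\ge c_0[\psi]_{r_0}^2$.
\end{lemma}

\begin{proof}
Suppose first that $[\psi]_\infty<\infty$. Split $e^{-i\theta}\psi$ into its angular mean and the rest. The form $\mathcal Q_\infty$ splits accordingly. On the first part it equals $\int f^2|\nabla(\psi/V)|^2+2f^2\eta^2$. For the second part, $\varphi/r$ is square integrable at infinity, so the quoted theorem applies. Thus $\mathcal Q_\infty\ge0$, and its null space is spanned by $iV$, $\partial_1V$ and $\partial_2V$.

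If the lemma fails, there are $r_n\to\infty$ and $\psi_n$ with $[\psi_n]_{r_n}=1$ for which the left side is at most $o(1)$. We may take $\psi_n\perp iV$ in $H^1(B_2)$. The integrand \eqref{polar} is pointwise coercive for large $r$. By lower semicontinuity, a local weak limit $\psi$ satisfies $\mathcal Q_\infty(\psi)+\vartheta|\mathsf m(\psi)|^2\le0$. Hence $\psi=0$. The lower order terms then tend to zero on each fixed disc. This forces $[\psi_n]_{r_n}\to0$, a contradiction.
\end{proof}

\subsection{The a priori estimate}

\begin{proposition}\label{coer}
There is $K_0$, depending only on $\SS$ and $d$, such that the following holds for each fixed $K\ge K_0$ and all large $R$. If $P_Kp=0$, then
$$\|(\psi,a)\|_*^2\le\Ot(1)\,\J_q''(0)[(\psi,a),(\psi,a)] .$$
\end{proposition}

\begin{proof}
We may assume that $\psi\in C_c^\infty$. Denote the quadratic form by $\mathcal H$. We call a term \emph{negligible} if it is $\Ot(R^{-1/2})\|(\psi,a)\|_*^2$.

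Choose the normal frame obtained from $(\mathbf e(t),e_3)$ by the smallest rotation taking $\dot{\mathbf e}(t)$ to $\tt$. Let $\alpha\in\R^2$ be the normal components of $a'$, and let $\beta$ be its tangential component. Regard $\hat a=\delta Rp$ as an $\R^2$-valued function. The angle of the rotation is $O(\delta)$, so
\begin{equation}\label{ab}
|\alpha-\hat a'|\le o(\delta)|a'|+o(1)\frac{|a|}R,\qquad|\beta|\le o(1)\Big(|a'|+\frac{|a|}\ell\Big).
\end{equation}

\emph{Step 1. Reduction to the energy.} Replace $\sigma$ by $\sigma_0$ in the definition of $w$, and put $h_0=\psi-i\sigma_0U$. This leaves the first order term $\psi$ unchanged. It changes the second order term by $i(\sigma-\sigma_0)h_0+\frac12(\sigma-\sigma_0)^2U$. We have $\|\sigma-\sigma_0\|_{H^1}\le C\|\nabla\sigma_0\|$. By the pointwise bound on $S(U)$, the change in the second derivative of $I$ is negligible. From now on we use $\sigma_0$.

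The second order term of $j(w)$ is $j(h_0)+2\langle U,h_0\rangle d\sigma_0$. Modulo exact forms, its first order term is $2\langle ih_0,dU\rangle+(\rho^2-1)d\sigma_0$. Because of the factor $c$, all momentum terms in \eqref{pull} are therefore negligible, except the one in \eqref{area}. Hence, up to negligible terms,
\begin{equation}\label{s1}
\mathcal H\ge E''+\|P_RZ_1\|^2_{L^2(R\,dt)}-C\ell^{-2}\|a\|^2 .
\end{equation}
Here $E''$ is the second derivative of the first integral in \eqref{pull}, and $Z_1$ is the first derivative of $Z$.

\emph{Step 2. The region $r>r_0$,} where $r_0$ is a large constant. Put
$$G=\nabla\varphi-M^Tv,\qquad H=\nabla\eta-M^T\nabla\rho,\qquad\N_{\rm out}^2=\int_{r>r_0}|G|^2+|H|^2+\eta^2 .$$
Let $\varsigma_2(M)$ be the quadratic part of $\det(1+M)$. The integrand of $E''$ is
\begin{align*}
&|H|^2+\rho^2|G|^2+(3\rho^2-1+|v|^2)\eta^2+4\rho\eta\,v\cdot G\\
&\quad-2M\nabla\rho\cdot H-2\rho^2Mv\cdot G+2\varsigma_2(M)e(U)\\
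&\quad+2\tr M\,\big[\nabla\rho\cdot H+\rho^2v\cdot G+\rho(|v|^2+\rho^2-1)\eta\big].
\end{align*}
The integral of the first line is at least $\frac12\N_{\rm out}^2$.

Write $M=M_1+M_2$, with $M_1=\chi(r/\ell)\,a'\otimes\nabla s$ and $M_2=a\otimes\nabla\chi(r/\ell)$. On the support of $M_2$ we have $|M_2|\le C|a|/\ell$ and $e(U)\le C\ell^{-2}$. Both matrices have rank at most one, so $|\varsigma_2(M)|\le C|M_1||M_2|$. Next, $M_1\nabla\rho=0$, and Lemma \ref{vel} gives $\|M_1v\|=o(1)\|a'\|$.

For the last line, note that $\tr M_1\,dx=\chi(r/\ell)\beta\,dy\,ds$. Since $Mv_0=0$, we have $v_0\cdot G=r^{-2}\partial_\theta\varphi$, which integrates to zero on each circle. We may therefore replace $v\cdot G$ by $(v-v_0)\cdot G$ in the term with $\tr M_1$. The functions $v-v_0$, $\nabla\rho$ and $|v|^2+\rho^2-1$ are bounded in $L^2$ on each normal annulus $r_0<r<2\ell$. Using \eqref{ab}, we conclude that
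\begin{equation}\label{s2}
E''_{r>r_0}\ge\tfrac12\N_{\rm out}^2-\big(o(1)\|a'\|+C\ell^{-1}\|a\|\big)\big(\N_{\rm out}+\|a'\|\big).
\end{equation}

\emph{Step 3. The region $r<r_0$.} Here $U=e^{i\omega}V(y)$, with $|\nabla\omega|\le\Ot(R^{-1})(1+|\log r|)$. We identify $\psi$ with $e^{-i\omega}\psi$. The terms containing $\nabla\omega$, the curvature or the rotation of the frame are negligible. Without them, the energy density in \eqref{pull} is
$$(1+\beta)\Big[\tfrac12|\nabla_yw|^2+\tfrac14(1-|w|^2)^2\Big]+\frac{|\partial_sw-\alpha\cdot\nabla_yw|^2}{2(1+\beta)} .$$
The first variation of the planar energy on $B_{r_0}$ is $f'(r_0)\oint\eta$, which is at most $C[\psi]_{r_0}$ in absolute value. Put $D=\partial_s\psi-\alpha\cdot\nabla V$ on $\{r<r_0\}$. Up to negligible terms,
\begin{equation}\label{s3}
E''_{r<r_0}\ge\int_\Gamma\big(\mathcal Q_{r_0}(\psi)-C|\beta|[\psi]_{r_0}\big)ds+\|D\|^2 .
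\end{equation}

We next use $Z_1$ to control $\mathsf m(\psi)$ and $a'$. Use $\varsigma=Rt$ as the variable along $\Gamma$, so that $d\varsigma/ds=1+o(1)$. Put $\tilde\psi=\psi-\hat a\cdot\nabla V$ and
$$Z_0(\varsigma)=\lambda_0\hat a(\varsigma)+2\iint\nabla_yk(y,\tilde\varsigma-\varsigma)\,\langle V(y),\tilde\psi(y,\tilde\varsigma)\rangle\,dy\,d\tilde\varsigma .$$
This is the expression that $Z_1$ would have for a straight vortex, since
$$Z_1(t)=\Pi_t\int\nabla k(x-\gamma_q(t))\,\big[2\langle U,\psi\rangle-(X(x)-a(t))\cdot\nabla\rho^2\big]\,dx$$
in the original variables. Define
$$\N^2=\N_{\rm out}^2+\|D\|^2+\int_\Gamma[\psi]_{r_0}^2ds+\|a'\|^2,\qquad\mathcal O=o(1)\N+C\ell^{-1}\|a\| .$$
Then $\|Z_1-Z_0\|\le\mathcal O$, and \eqref{ab} gives $\|\partial_\varsigma\tilde\psi\|_{L^2(r<1)}\le2\|D\|+\mathcal O$. From the definition of $Z_0$,
$$\|\partial_\varsigma Z_0-\lambda_0\partial_\varsigma\hat a\|+\|Z_0-\mathsf m(\psi)\|\le C\|\partial_\varsigma\tilde\psi\|_{L^2(r<1)} .$$
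The symbol of $\partial_\varsigma$ has modulus at most $1$ on $\mathsf E_R$, and at least $1$ on its complement. Also $\hat a\in\mathsf E_R$. Applying $P_R$ to $\partial_\varsigma Z_0-\lambda_0\partial_\varsigma\hat a$ therefore bounds $\partial_\varsigma\hat a$, and applying $1-P_R$ bounds $(1-P_R)Z_0$. We obtain
$$\|a'\|+\|\mathsf m(\psi)\|\le C_1\big(\|P_RZ_1\|+\|D\|\big)+\mathcal O,$$
with $C_1$ independent of $r_0$.

Take $\vartheta$ small compared with $C_1^{-2}$, and fix $r_0$ by Lemma \ref{planar}. Combining the last estimate with \eqref{s1}--\eqref{s3}, we get, up to negligible terms,
\begin{equation}\label{garding}
\mathcal H\ge C^{-1}\N^2-C\ell^{-2}\|a\|^2 .
\end{equation}

\emph{Step 4. The logarithmic tension.} Poincar\'e's inequality for $a$ misses the last term of \eqref{garding} by a factor $\log R$. We recover this factor from the phase. Let
$$g(s)=\frac1{\pi\log(\sqrt R/r_0)}\int_{r_0<r<\sqrt R}\varphi\,v_0\,dy,$$
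written in the normal frame. On this annulus, $\nabla_y\varphi$ is the normal part of $G$, and $\partial_s\varphi=G\cdot\partial_sx+v\cdot a'$. The field $v_0$ has zero angular mean, so $\|g\|\le C\sqrt R\,\N$. Moreover, $\int v_0\otimes v_0\,dy=\pi\log(\sqrt R/r_0)\,I$. The Cauchy--Schwarz inequality and \eqref{vexp} give $\|g'-\alpha\|\le C\delta\N$.

Since $\hat a=(1-P_K)g+(1-P_K)(\hat a-g)$, we deduce from \eqref{ab} that
$$\|a\|\le C\sqrt R\,\N+\frac{CR}K\Big(\delta\N+o(1)\frac{\|a\|}R\Big).$$
Thus $\ell^{-1}\|a\|\le(C/K+o(1))\N$. If $K$ is large, \eqref{garding} gives $\N^2\le C\mathcal H$ up to negligible terms.

Finally, $\|M^Tv\|_{L^2(r>r_0)}\le\Ot(1)\N$, so $\int_{r>1}|\nabla\varphi|^2\le\Ot(1)\N^2$. By \eqref{hardy}, this controls the multiple of $iV$ that is omitted from $[\psi]_{r_0}$. Hence $\|(\psi,a)\|_*\le\Ot(1)\N$, and the negligible terms can be absorbed.
\end{proof}

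\section{The nonlinear problem and proof of Theorem \ref{main}}

We first show that a persistent family forces a critical point. The argument is the retraction principle of Wa\.zewski and Conley \cite{Co}.

\begin{lemma}\label{block}
Let a smooth function $\mathfrak a$ on a finite-dimensional space have a persistent family. Let $\mathcal D$ be a neighborhood of the family. Every smooth function whose gradient is uniformly close enough to $\nabla\mathfrak a$ on $\mathcal D$ has a critical point in $\mathcal D$.
\end{lemma}

\begin{proof}
The map $(b,e)\mapsto q_b+e$, with $e\in\ker\pi_b$, is a local diffeomorphism near the zero section. We pull both functions back by it. By the Morse lemma with parameters, we may assume that $\mathfrak a=\mathfrak a_0(b)+|e_+|^2-|e_-|^2$, for a splitting of the bundle.

Choose a regular value $\beta$ of $\mathfrak a_0$ between $\min_B\mathfrak a_0$ and $\min_{\partial B}\mathfrak a_0$. Let $\mathcal W=\{\mathfrak a_0\le\beta,\ |e_\pm|\le r_1\}$, with $r_1$ small. Use a metric given by a connection that preserves the splitting and the norms. The field $-\nabla\mathfrak a$ points strictly outwards on the face $\mathcal W^-=\{|e_-|=r_1\}$, and strictly inwards on the other faces. The same holds for the perturbed gradient.

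If the perturbed function had no critical point in $\mathcal W$, every trajectory would reach $\mathcal W^-$. The flow would then deform $\mathcal W$ onto $\mathcal W^-$. This is impossible, since $H_*(\mathcal W,\mathcal W^-;\Z_2)\ne0$ by the Thom isomorphism.
\end{proof}

\begin{proof}[Proof of Proposition \ref{glue}]
\emph{Step 1. The high frequencies of the filaments.} The quadratic form in the barycenter is nondegenerate on $\mathcal T^\perp$. So $(q_b)$ is also a persistent family for $\A$ on $\mathcal T^\perp\subset H^1(\SS)$. Fix $d>0$ and a small $H^1$ neighborhood of the family on which the strands are at least $2d$ apart. Every configuration in it has the braid type of some $q_b$.

Let $K\ge K_0$ be large. For $z\in\mathsf E_K$ near the family, the contraction principle gives a unique small $\mathsf h(z)\perp\mathsf E_K$ with
$$-\ddot{\mathsf h}+(1-P_K)\mathcal K(z+\mathsf h)=0 .$$
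It is smooth, and the linearized equation is invertible. Put $\mathfrak a(z)=\frac12\A(z+\mathsf h(z))$.

The maps $\pi_bP_K$ converge to $\pi_b$ in operator norm, smoothly in $b$. By the implicit function theorem, for large $K$ there is a nearby persistent family whose kernels contain $\mathsf E_K^\perp$. Its projection is a persistent family for $\mathfrak a$ on $\mathsf E_K\cap\mathcal T^\perp$. We now fix $K$, and let $z$ range over a small compact neighborhood of this family in $\mathsf E_K$.

Let $\mathsf P=P_{\sqrt R}-P_K$. By Lemma \ref{limit}, the equation $\mathsf P\nabla\A_R(z+\mathsf h)=0$, for $\mathsf h$ in the range of $\mathsf P$, reads
$$\mathsf h+(-m_R\partial_t^2)^{-1}\mathsf P\,(\mathcal K+\mathcal R_R)(z+\mathsf h)=0 .$$
The operators $(-m_R\partial_t^2)^{-1}\mathsf P$ are uniformly bounded from $H^3$ to $H^5$. As operators on $H^5$, they converge in norm to $(-\partial_t^2)^{-1}(1-P_K)$. Hence there is a solution, continuous in $z$, that tends to $\mathsf h(z)$ in $H^5$. Let $q_z$ be the sum of $z$ and this solution. Uniformly in $z$,
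\begin{equation}\label{galerkin}
P_K\nabla\A_R(q_z)=\nabla\mathfrak a(z)+o(1),\qquad\|(1-P_K)\nabla\A_R(q_z)\|_{L^2(\SS)}=O(R^{-3/2}).
\end{equation}

\emph{Step 2. The constrained problem.} Restrict $\J_{q_z}$ to $P_Kp=0$. By Lemma \ref{smooth} and Proposition \ref{coer}, its Hessian is bounded below by a negative power of $\log R$ throughout the ball of radius $R^{-1/4}$. We have $\|p\|_{L^2(\SS)}\le\Ot(R^{-1/2})\|(0,a)\|_*$. So \eqref{first} and \eqref{galerkin} show that its derivative at zero is $\Ot(R^{-1/2})$. It therefore has exactly one critical point in the ball. This point is a minimum, and
\begin{equation}\label{small}
\|(\psi_z,a_z)\|_*=\Ot(R^{-1/2}).
\end{equation}
Let $(u_z,Q_z)$ be the corresponding pair, and put $\mathcal E(z)=\J(u_z,Q_z)/(\pi R)$.

\emph{Step 3. Dependence on $z$.} Fix $R$. We claim that if $(\tilde z,u,Q)$ is close to $(z,u_z,Q_z)$, then $(u,Q)$ has coordinates close to $(\psi_z,a_z)$ in the chart at $q_{\tilde z}$.

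The coordinate $p=Q-q_{\tilde z}$ determines $\Phi$. The function $U_{q_z}-1\in H^1$ is continuous in $z$. Hence $u\circ\Phi=(U+h)e^{i\sigma}$, where $U=U_{q_{\tilde z}}$ and $(h,\sigma)$ is close to the pair determined by $\psi_z$. We must replace $\sigma$ by $\sigma+\phi$ so that the relation $\sigma=\Sigma\psi$ holds, with $\Sigma=\Sigma_{q_{\tilde z}}$. The equation for $\phi$ is
$$\phi=\Sigma(h+i\sigma U)-\sigma+\Sigma\big[(e^{-i\phi}-1)h+(e^{-i\phi}-1+i\phi)U\big].$$
The difference of the first two terms is small in $H^3$, by continuity. The operator $\Sigma$ is bounded from $L^2$ to $H^3$, and $h$ is small. So the right side is a contraction near $\phi=0$ in $H^3$. This proves the claim.

It follows that $(u_z,Q_z)$ is a local minimum of $\J$ on $\mathcal U\times\{P_KQ=z\}$. Now stay in the chart at $q_z$, and impose $P_Kp=\tilde z-z$. The implicit function theorem gives local minima that depend smoothly on $\tilde z$. By the claim, they are also local minima in the chart at $q_{\tilde z}$. By uniqueness, they equal $(u_{\tilde z},Q_{\tilde z})$.

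Thus $\mathcal E$ is smooth, and $\pi R\,\mathcal E'(z)[p]=\J_{q_z}'(\psi_z,a_z)[0,a]$ for $p\in\mathsf E_K$. For such $p$ of unit norm, $\|(0,a)\|_*=\Ot(R^{1/2})$. Lemma \ref{smooth}, \eqref{small} and \eqref{galerkin} then give
$$\nabla\mathcal E(z)=P_K\nabla\A_R(q_z)+\Ot(R^{-1})=\nabla\mathfrak a(z)+o(1).$$
By Lemma \ref{block}, for every large $R$ the restriction of $\mathcal E$ to $\mathsf E_K\cap\mathcal T^\perp$ has a critical point $z$. Write $(u,Q)=(u_z,Q_z)$.

\emph{Step 4. The added term vanishes.} For small $p\in\mathsf E_R$ we have
$$\J(u,Q+p)\ge\pi R\,\mathcal E(z+P_Kp),$$
with equality at $p=0$. Hence $\partial_Q\J(u,Q)$ vanishes on $\mathsf E_R\cap\mathcal T^\perp$. Also, $I$ is invariant under translations, and $u$ is a local minimum of $\J(\cdot,Q)$. So the last term of \eqref{J} is stationary under translations of $u$.

Put $\mathbb H(t)=\Pi_t\int\nabla k(x-\gamma_Q(t))\otimes\nabla|u|^2dx$. Moving $\gamma_Q$ by $a$ changes $Z$ by $\mathbb Ha$ to first order. Translating $u$ by $e\in\R^3$ changes it by $-\mathbb He$. By \eqref{small}, $\mathbb H(t)=\lambda_0\Pi_t+o(1)$ uniformly. The functions $t\mapsto\Pi_te$ are exactly the elements of $\mathcal T$. The two stationarity properties therefore give
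$$\Big|\int_\SS\langle P_RZ,p\rangle\Big|\le o(1)\|P_RZ\|_{L^2(\SS)}\|p\|_{L^2(\SS)}\qquad\text{for all }p\in\mathsf E_R .$$
Hence $P_RZ=0$. The first variation of $\J$ in $u$ is then $S(u)$. So $u$ solves \eqref{TW}, and it has finite energy because $u\in\mathcal U$.

\emph{Step 5. The vortex set.} By elliptic regularity, $u$ is smooth and uniformly continuous. Since $u-1\in L^6$, it tends to $1$ at infinity.

Take any sequence $R\to\infty$ and any points $x_R$. Center the solutions at $x_R$, multiply them by suitable constant phases, and pass to a subsequence. By \eqref{small} and Lemma \ref{vel}, they converge in $H^1_{\rm loc}$. The limit is $1$ if $\operatorname{dist}(x_R,\gamma_Q)\to\infty$. Otherwise it is the straight vortex along the limit line of $\gamma_Q$. The cubic nonlinearity is subcritical, so the convergence holds in $C^1_{\rm loc}$.

The zero of $V$ is nondegenerate. For large $R$, it follows that $u$ has exactly $N$ zeros in each meridian half-plane, and none on the axis. They are nondegenerate, have degree one about $\gamma_Q$, and lie at distance $o(1)$ from the $N$ points of $\gamma_Q$. Thus $u^{-1}(0)$ is a smooth closed braid isotopic to $\gamma_Q$, and hence to some $\gamma_{q_b}$.
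\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Apply Proposition \ref{glue} to the family given by Proposition \ref{orbits}. Every sufficiently small $c>0$ equals $R^{-1}\log R$ for some large $R$.
\end{proof}

\begin{thebibliography}{99}
\bibitem{Al} J. W. Alexander, A lemma on systems of knotted curves, Proc. Nat. Acad. Sci. USA 9 (1923).
\bibitem{AHLW} W. Ao, Y. Huang, Y. Liu, J. Wei, Generalized Adler--Moser polynomials and multiple vortex rings for the Gross--Pitaevskii equation, SIAM J. Math. Anal. 53 (2021).
\bibitem{BR} J. Bellazzini, D. Ruiz, Finite energy traveling waves for the Gross--Pitaevskii equation in the subsonic regime, Amer. J. Math. 145 (2023).
\bibitem{BGS} F. B\'ethuel, P. Gravejat, J.-C. Saut, Travelling waves for the Gross--Pitaevskii equation II, Comm. Math. Phys. 285 (2009).
\bibitem{BOS} F. B\'ethuel, G. Orlandi, D. Smets, Vortex rings for the Gross--Pitaevskii equation, J. Eur. Math. Soc. 6 (2004).
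\bibitem{BS} F. B\'ethuel, J.-C. Saut, Travelling waves for the Gross--Pitaevskii equation I, Ann. Inst. H. Poincar\'e Phys. Th\'eor. 70 (1999).
\bibitem{Ch} D. Chiron, Vortex helices for the Gross--Pitaevskii equation, J. Math. Pures Appl. 84 (2005).
\bibitem{CP} D. Chiron, E. Pacherie, Smooth branch of travelling waves for the Gross--Pitaevskii equation in $\R^2$ for small speed, arXiv:1911.03433.
\bibitem{Co} C. Conley, Isolated Invariant Sets and the Morse Index, Amer. Math. Soc., 1978.
\bibitem{CJ} A. Contreras, R. L. Jerrard, Nearly parallel vortex filaments in the 3D Ginzburg--Landau equations, Geom. Funct. Anal. 27 (2017).
\bibitem{DPMR1} J. D\'avila, M. del Pino, M. Medina, R. Rodiac, Interacting helical vortex filaments in the 3-dimensional Ginzburg--Landau equation, arXiv:1901.02807.
\bibitem{DPMR2} J. D\'avila, M. del Pino, M. Medina, R. Rodiac, Interacting helical traveling waves for the Gross--Pitaevskii equation, arXiv:2103.10718.
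\bibitem{PFK} M. del Pino, P. Felmer, M. Kowalczyk, Minimality and nondegeneracy of degree-one Ginzburg--Landau vortex as a Hardy's type inequality, Int. Math. Res. Not. 2004, no. 30.
\bibitem{PJMW} M. del Pino, R. Juneman, M. Musso, J. Wei, On the vortex filament conjecture for the Gross--Pitaevskii equation, arXiv:2609.13078.
\bibitem{PK} M. del Pino, M. Kowalczyk, Renormalized energy of interacting Ginzburg--Landau vortex filaments, J. London Math. Soc. 77 (2008).
\bibitem{PKM} M. del Pino, M. Kowalczyk, M. Musso, Variational reduction for Ginzburg--Landau vortices, J. Funct. Anal. 239 (2006).
\bibitem{EP1} A. Enciso, D. Peralta-Salas, Knots and links in steady solutions of the Euler equation, Ann. of Math. 175 (2012).
\bibitem{EP2} A. Enciso, D. Peralta-Salas, Approximation theorems for the Schr\"odinger equation and quantum vortex reconnection, Comm. Math. Phys. 387 (2021).
\bibitem{Gr} P. Gravejat, A non-existence result for supersonic travelling waves in the Gross--Pitaevskii equation, Comm. Math. Phys. 243 (2003).
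\bibitem{GLQW} C. Gui, S. Lai, G. Qin, J. Wei, Planar Gross--Pitaevskii traveling waves at every subsonic speed, arXiv:2609.08906.
\bibitem{HH} R.-M. Herv\'e, M. Herv\'e, \'Etude qualitative des solutions r\'eelles d'une \'equation diff\'erentielle li\'ee \`a l'\'equation de Ginzburg--Landau, Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire 11 (1994).
\bibitem{JR} C. A. Jones, P. H. Roberts, Motions in a Bose condensate IV. Axisymmetric solitary waves, J. Phys. A 15 (1982).
\bibitem{KKI} D. Kleckner, L. H. Kauffman, W. T. M. Irvine, How superfluid vortex knots untie, Nature Physics 12 (2016).
\bibitem{KMD} R. Klein, A. Majda, K. Damodaran, Simplified equations for the interaction of nearly parallel vortex filaments, J. Fluid Mech. 288 (1995).
\bibitem{LWWY} Y. Liu, Z. Wang, J. Wei, W. Yang, From KP-I lump solution to travelling waves of Gross--Pitaevskii equation, arXiv:2110.15472.
\bibitem{LW} Y. Liu, J. Wei, Multivortex traveling waves for the Gross--Pitaevskii equation and the Adler--Moser polynomials, SIAM J. Math. Anal. 52 (2020).
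\bibitem{Man} V. O. Manturov, A combinatorial representation of links by quasitoric braids, European J. Combin. 23 (2002).
\bibitem{Mar} M. Mari\c s, Traveling waves for nonlinear Schr\"odinger equations with nonzero conditions at infinity, Ann. of Math. 178 (2013).
\bibitem{MS} J. Miralda-Escud\'e, M. Schwarzschild, On the orbit structure of the logarithmic potential, Astrophys. J. 339 (1989).
\bibitem{POB} D. Proment, M. Onorato, C. F. Barenghi, Vortex knots in a Bose--Einstein condensate, Phys. Rev. E 85 (2012).
\bibitem{Ro} L. Rosenhead, The spread of vorticity in the wake behind a cylinder, Proc. Roy. Soc. London A 127 (1930).
\bibitem{Ke} W. Thomson (Lord Kelvin), Vortex statics, Proc. Roy. Soc. Edinburgh 9 (1875--78).
\end{thebibliography}

\end{document}
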